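\documentclass[11pt,letterpaper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage{microtype}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\rem}{rem}
\DeclareMathOperator{\im}{im}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\dbar}{\bar\partial}
\newcommand{\pdbar}{\partial\dbar}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cI}{\mathcal{I}}
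\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\Ob}{\mathcal{O}^{b}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\tX}{\tilde X}
\newcommand{\hd}{\hat d}

\begin{document}

\title[Relative cycle spaces in Fujiki's class $\cC$]
{Relative cycle spaces of smooth families\\ of manifolds in Fujiki's class $\cC$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\pi\colon X\to S$ be a proper holomorphic submersion onto a simply
connected complex manifold. Suppose that each fiber is bimeromorphic to a
compact K\"ahler manifold. We prove that the irreducible components of the
relative Barlet space are proper over $S$, for cycles of every dimension.
Consequently, Popovici's properness conjecture for limits of K\"ahler manifolds
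holds whenever the limit lies in Fujiki's class $\cC$, and uniruledness is
invariant under smooth deformations within this class.
\end{abstract}

\maketitle

\section{Introduction}

Let $\pi\colon X\to S$ be a \emph{family}, that is, a proper holomorphic
submersion with connected fibers between connected complex manifolds. The
compact $p$-cycles contained in the fibers $X_s$ form a complex space
$\cB_p(X/S)$ over $S$, the relative Barlet space \cite{Barlet75}. Subvarieties
of the fibers can be specialized when the irreducible components of this space
are proper over $S$, and properness amounts to a bound on their volumes. Such a
bound is not automatic: it fails, already for divisors, in the examples of
Fujiki--Pontecorvo \cite{FP10}.

A compact complex manifold is in \emph{Fujiki's class $\cC$} if it is
bimeromorphic to a compact K\"ahler manifold. The irreducible components of its
cycle space are then compact \cite{Fujiki78}; see also \cite{Lieberman78}.
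Non-K\"ahler members of this class occur as limits of K\"ahler manifolds
\cite{Hironaka62}, and there the relative question is much less understood. It
was formulated by Popovici \cite{Popovici10} as follows.

\begin{conjecture}\label{conj:proper}
Let $\pi\colon X\to\Delta$ be a family over the disc such that $X_t$ is
K\"ahler for $t\neq0$. Then every irreducible component of $\cB_p(X/\Delta)$ is
proper over $\Delta$, for every $p$.
\end{conjecture}

Properness has been known in three situations. The first is that of a simply
connected base over which all fibers are K\"ahler; see
\cite[Proposition 2.6]{GLR13}, \cite{LL24} and \cite[Proposition 2.6]{RW26}.
The second is that of divisors, where strongly Gauduchon metrics on the fibers
bound the volumes \cite{Popovici10,Barlet15}. The third is due to Fujiki
\cite{Fujiki78} and requires the \emph{morphism} $\pi$ to be meromorphically
dominated by a K\"ahler morphism. It covers families of Moishezon manifolds over
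a small disc \cite{Fujiki81,RT21}, and it underlies the recent bimeromorphic
rigidity theorem of Rao--Wang \cite{RW26}. This hypothesis is far stronger than
asking that the fibers be in class $\cC$. For instance, a general
one-parameter deformation of a K3 surface does not satisfy it.

In this paper we show that the condition on the fibers suffices, in every
codimension and over a base of any dimension.

\begin{theorem}\label{thm:main}
Let $\pi\colon X\to S$ be a family all of whose fibers belong to class $\cC$.
Suppose that the monodromy of $R^2\pi_*\R$ is finite, as is the case when $S$
is simply connected. Then, for every $p$, each irreducible component of
$\cB_p(X/S)$ is proper over $S$.
\end{theorem}

No fiber is assumed to be K\"ahler, and the component need not dominate $S$.
The hypothesis on the monodromy cannot be dropped, even for projective fibers
\cite[Remark 4.3]{Fujiki78}.

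\begin{corollary}\label{cor:conj}
Conjecture~\ref{conj:proper} holds whenever $X_0$ belongs to class $\cC$. In
particular, it holds if $c_1(X_t)=0$ in $H^2(X_t,\R)$ for $t\ne0$.
\end{corollary}

The second assertion uses Li's theorem \cite[Theorem 1.2]{Li26} that $X_0$ is
then in class $\cC$. It is expected that $X_0$ is always in class $\cC$
\cite{Li24,Li26}, and Corollary~\ref{cor:conj} reduces
Conjecture~\ref{conj:proper} to this statement. We do not prove
Conjecture~\ref{conj:proper} for an arbitrary limit. Without assuming
$X_0\in\cC$ we obtain the following.

\begin{theorem}\label{thm:disc}
In the situation of Conjecture~\ref{conj:proper}, assume one of the following:
\begin{enumerate}[label=\textup{(\roman*)}]
\item $X_0$ satisfies the $\pdbar$-lemma;
\item some class $a\in H^2(X,\R)$ is K\"ahler on $X_t$ for all $t$ in a
nonempty open set.
\end{enumerate}
Then every irreducible component of $\cB_p(X/\Delta)$ that does not lie
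entirely over $0$ is proper over $\Delta$.
\end{theorem}

Theorem~\ref{thm:main} also removes the hypothesis on the morphism from
Fujiki's theorem on deformations of uniruled manifolds
\cite[Proposition 2.3]{Fujiki81}; see also Levine \cite{Levine81}.

\begin{corollary}\label{cor:uniruled}
Let $\pi\colon X\to S$ be a family of manifolds in class $\cC$. If one fiber is
uniruled, then every fiber is uniruled.
\end{corollary}

Let us describe the method. Near a non-K\"ahler fiber, cohomology controls the
mass of closed positive $(1,1)$-currents, but it gives no direct control in
higher codimension. We therefore encode cycles in the singularities of
$(1,1)$-currents.

First, we transport a K\"ahler class along a family of modifications of the
fibers (Proposition~\ref{prop:transport}). This extends the invariance of the
K\"ahler cone due to Demailly--P\u{a}un \cite[Theorem 0.9]{DP04}. A path in the
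parameter space may be very long, so we replace parallel transport by the
action of a real algebraic group. The resulting classes stay bounded over
compact subsets of $S$.

Then we prove that the multiplier ideals of currents of bounded mass form a
relatively compact subset of the Douady space (Theorem~\ref{thm:compact}). On a
K\"ahler manifold, related volume bounds come from Demailly's
self-intersection inequality \cite{Demailly92}. Our argument uses no K\"ahler
form. As in the construction of standard bases, we rescale the obstruction to
flatness to obtain new generators, and the process stops by the Noetherian
property. Its local tools are those of Cartan and Douady \cite{Douady66}.

Finally, we choose an ideal whose blow-up is K\"ahler and which is itself a
multiplier ideal. The support of the cycle is the set where this ideal differs
from a second multiplier ideal. The compactness theorem then bounds the cycles
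and the K\"ahler models at the same time.

\section{Preliminaries}\label{sec:prelim}

We denote by $n$ the dimension of the fibers and fix a Hermitian form $h$ on
$X$. The volume of a $p$-cycle $Z$ is $\int_Zh^p$, and the mass of a positive
$(1,1)$-current $T$ on $X_s$ is $\int_{X_s}T\wedge h^{n-1}$. A \emph{Zariski
open} set is the complement of a nowhere dense closed analytic subset.

\subsection{Cycle spaces and Douady spaces}

The volume is continuous on $\cB_p(X/S)$. A set of cycles of bounded volume
lying over a compact subset of $S$ is relatively compact
\cite{Fujiki78,Lieberman78}. We write $\cD=\cD(X/S)$ for the reduced relative
Douady space \cite{Douady66,Pourcin69} and regard its points as coherent ideals
on the fibers. It is a closed subspace of $\cD(X)\times S$. Both $\cD$ and
$\cB_p(X/S)$ have countable topology \cite{Fujiki79}.

\begin{lemma}\label{lem:support}
For pairs $(\fa,\fa')$ in a compact subset of $\cD\times_S\cD$ with
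$\fa'\subset\fa$, the sum of the volumes of the irreducible components of
$\supp(\fa/\fa')$ is bounded.
\end{lemma}

\begin{proof}
The pairs with $\fa'\subset\fa$ form a closed analytic subset $Q$. Over $Q$,
the kernel of the map between the two universal quotients commutes with base
change, by flatness. Hence the sets $\supp(\fa/\fa')$ are the fibers of an
analytic set $\mathcal Z\subset X\times Q$ which is proper over $Q$.

We prove the bound for any such $\mathcal Z$ by induction on $\dim Q$, and may
assume that $Q$ is irreducible. Over a Zariski open set, only the finitely many
components of $\mathcal Z$ dominating $Q$ contribute. By flattening
\cite{Hironaka75}, their general fibers extend to analytic families of cycles
over a modification of $Q$. Their volumes are therefore locally bounded on $Q$.
The induction hypothesis applies to the remaining analytic subset of $Q$.
\end{proof}

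\subsection{Very general fibers}

A subset of a complex manifold is \emph{negligible} if it lies in a countable
union of locally closed complex submanifolds of positive codimension. We shall
use that the complement of countably many submanifolds of real codimension at
least two in a connected manifold is dense and connected.

\begin{lemma}\label{lem:general}
Let $Y\to P$ be a family of manifolds in class $\cC$. There is a negligible set
$N\subset P$ such that every $c\notin N$ has the following properties.
\begin{enumerate}[label=\textup{(\roman*)}]
\item Every irreducible subvariety $V\subset Y_c$ extends to an analytic family
of cycles $V_{c'}\subset Y_{c'}$, for $c'$ near $c$.
\item Over a neighborhood $U$ of $c$ there are a family $\hat Y\to U$ of
K\"ahler manifolds and a $U$-morphism $\nu\colon\hat Y\to Y|_U$ which is a
modification on each fiber. Property \textup{(i)} holds at $c$ for $\hat Y$ as
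well.
\end{enumerate}
\end{lemma}

\begin{proof}
Partition the relative Barlet and Douady spaces of $Y$ into countably many
connected locally closed submanifolds on which the map to $P$ has constant
rank. By generic flatness \cite{Frisch67} we may assume that, over each Douady
stratum, the blow-up of the universal ideal and its exceptional divisor are
flat. The blow-up then commutes with restriction to the fibers.

Put into $N$ the images of the strata which are not submersive over $P$. For
$c\notin N$, any point of a stratum over $c$ lies on a local section. This
gives (i). Apply the same remark to an ideal on $Y_c$ whose blow-up is a
K\"ahler manifold. We obtain $\hat Y$, because smoothness and the K\"ahler
property are open \cite{KS60}. Countably many such sets $U$ cover
$P\setminus N$. We enlarge $N$ so that (i) holds for each of the corresponding
families $\hat Y$.
\end{proof}

\subsection{Hodge theory, masses and multiplier ideals}

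Manifolds in class $\cC$ satisfy the $\pdbar$-lemma \cite{DGMS75}. On a
$\pdbar$-manifold the Hodge decomposition holds and is compatible with cup
products and pull-backs. The \emph{Weil derivation} $W$ of the real cohomology
ring acts on $H^{p,q}$ by $i(p-q)$.

Let $\pi$ be a family of $\pdbar$-manifolds for which $R^2\pi_*\R$ is constant,
with fiber $H$. The Hodge numbers are constant and the Hodge filtration varies
holomorphically. Hence $W_s\in\End H$ is real analytic in $s$. It satisfies
$W_s^3+4W_s=0$, and its kernel is $H^{1,1}(X_s,\R)$. The next estimate is the
usual consequence of the strongly Gauduchon property \cite{Popovici13}.

\begin{lemma}\label{lem:mass}
For such a family and every compact set $K\subset S$ there is a constant $C$
such that a closed positive $(1,1)$-current $T$ on $X_s$, $s\in K$, has mass at
most $C\|[T]\|_H$.
\end{lemma}

\begin{proof}
Let $\omega$ be a Gauduchon form on $X_{s_0}$. By the $\pdbar$-lemma,
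$\partial\omega^{n-1}=\dbar\eta$ for an $(n,n-2)$-form $\eta$. The real form
$\Gamma=\omega^{n-1}-\eta-\bar\eta$ is closed. In a differentiable
trivialization, its $(n-1,n-1)$-part remains strictly positive on the nearby
fibers. There the mass of $T$ is at most a constant times
$\int T\wedge\Gamma=[T]\cdot[\Gamma]$.
\end{proof}

We normalize $dd^c$ by $dd^c\log|f|^2=[f=0]$. If $T=dd^c\varphi$ locally, the
multiplier ideal $\cJ(T)$ consists of the germs $f$ such that
$|f|^2e^{-\varphi}$ is integrable. It is coherent.

\begin{lemma}\label{lem:current}
Let $\mu\colon\tilde Y\to Y$ be a modification of manifolds in class $\cC$, with
Jacobian divisor $R$. Let $D$ be an effective divisor on $\tilde Y$ and
$x\in H^2(Y,\R)$. If $\mu^*x-[D+R]$ is K\"ahler, then $x$ contains a closed
positive $(1,1)$-current $T$ with $\cJ(T)=\mu_*\cO(-D)$.
\end{lemma}

\begin{proof}
The class $x$ is represented by a closed $(1,1)$-form $\theta$. For a K\"ahler
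form $\omega$ in $\mu^*x-[D+R]$, write $\omega+[D+R]=\mu^*\theta+dd^c\psi$. Then
$\psi=\varphi\circ\mu$ for a $\theta$-plurisubharmonic function $\varphi$. Put
$T=\theta+dd^c\varphi$. Locally, $\psi$ differs from $\log|s_Ds_R|^2$ by a smooth
function, where $s_D$ and $s_R$ are equations of $D$ and $R$. After a change of
variables, $f\in\cJ(T)$ means that $|f\circ\mu|^2/|s_D|^2$ is locally
integrable. This holds exactly when $s_D$ divides $f\circ\mu$.
\end{proof}

\section{Transport of K\"ahler classes on modifications}\label{sec:transport}

\subsection{Orbits of Weil derivations}

The first part of the following lemma is Richardson's tangent space argument
\cite{Richardson67}.

\begin{lemma}\label{lem:orbit}
Let $G$ be the identity component of a real algebraic subgroup of $\GL(H)$, with
Lie algebra $\fg$. Put $\mathcal V=\{W\in\End H:W^3+4W=0\}$. Let
$W_0\in\fg\cap\mathcal V$, let $O$ be its $G$-conjugacy class, and let $L^0$ be
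the identity component of its centralizer $L\subset G$.
\begin{enumerate}[label=\textup{(\roman*)}]
\item The set $O$ is open and closed in $\fg\cap\mathcal V$.
\item For every compact $O'\subset O$ there is a compact $G'\subset G$ such that
$gW_0g^{-1}\in O'$ implies $g\in G'L^0$.
\end{enumerate}
\end{lemma}

\begin{proof}
The set $\mathcal V$ is a finite disjoint union of closed $\GL(H)$-conjugacy
classes. Its tangent space at $W$ is $[\End H,W]$. For $W\in\fg\cap\mathcal V$,
the operator $\operatorname{ad}W$ is semisimple and preserves $\fg$. Hence
$\fg\cap[\End H,W]=[\fg,W]$. Near $W$, the intersection $\fg\cap\mathcal V$
therefore lies in a submanifold of the same dimension as the $G$-orbit of $W$.
So all $G$-orbits are open in $\fg\cap\mathcal V$, and (i) follows.

The group $L$ is open and closed in a real algebraic group, so it has finitely
many components. Thus $G/L^0\to G/L\cong O$ is a finite covering, which gives
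(ii).
\end{proof}

\subsection{The transport theorem}

\begin{proposition}\label{prop:transport}
Let $\pi\colon X\to S$ be a family of $\pdbar$-manifolds for which $R^2\pi_*\R$
is constant, with fiber $H$. Let $\sigma\colon P\to S$ be a holomorphic map from
a connected manifold such that every $X_{\sigma(c)}$ is in class $\cC$. Let
$\tX\to P$ be a family, $\mu\colon\tX\to X\times_SP$ a $P$-morphism which is a
modification on each fiber, and $D$ a divisor on $\tX$. Suppose that
$\mu^*x_0-[D]$ is K\"ahler on $\tX_{c_0}$, for some $c_0\in P$ and $x_0\in H$.

Then there is a negligible set $N\subset P$ with the following property. For
every compact $K\subset S$ there is a bounded set $H_K\subset H$ such that, for
each $c\in\sigma^{-1}(K)\setminus N$, the class $\mu^*x-[D]$ is K\"ahler on
$\tX_c$ for some $x\in H_K$. If $x_0$ has type $(1,1)$ on every $X_{\sigma(c)}$,
one can take $x=x_0$.
\end{proposition}

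\begin{proof}
Write $W_c=W_{\sigma(c)}$. Consider all vectors of $H$, and all polynomials on
$H$, which are annihilated by every $W_c$, $c\in P$. Let $G$ be the identity
component of the real algebraic group fixing them. Its Lie algebra contains all
$W_c$. Since $P$ is connected, Lemma~\ref{lem:orbit} shows that they lie in the
conjugacy class $O$ of $W_{c_0}$. Let $N$ be given by Lemma~\ref{lem:general}
for $\tX\to P$.

\emph{Step 1: invariance of intersection numbers.} For $c\notin N$ and an
irreducible subvariety $V\subset\tX_c$ of dimension $q$, define a polynomial on
$H$ by
\[
p_V(x)=\int_V(\mu^*x-[D])^q .
\]
For $c'$ near $c$ it is also given by integration over the cycle $V_{c'}$. The
Weil derivation of $\tX_{c'}$ annihilates $[D]$, and its image integrates to
zero over $V_{c'}$. Hence $W_{c'}$ annihilates $p_V$ for all $c'$ near $c$. By
real analyticity, the same holds for all $c'\in P$. Thus $p_V$ is
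$G$-invariant.

\emph{Step 2: the K\"ahler condition is open and closed.} The pairs
$(c,g)\in P\times G$ with $gW_{c_0}g^{-1}=W_c$ form a principal $L$-bundle over
$P$. Let $M$ be its connected component through $(c_0,1)$; it maps onto $P$. For
$(c,g)\in M$ the class
\[
\alpha(c,g)=\mu^*(gx_0)-[D]
\]
has type $(1,1)$ on $\tX_c$. The set where it is K\"ahler is nonempty, and it is
open by K\"ahler stability \cite{KS60}. Let $M'\subset M$ be the part over
$P\setminus N$, which is dense and connected. We show that the K\"ahler
condition is closed in $M'$.

Let $(c_j,g_j)\to(c,g)\in M'$, with $\alpha_j=\alpha(c_j,g_j)$ K\"ahler, and put
$\alpha=\alpha(c,g)$. For every irreducible $V\subset\tX_c$ of dimension $q$ and
large $j$, Step 1 gives
\begin{equation}\label{eq:positive}
\int_V\alpha^q=p_V(gx_0)=p_V(g_jx_0)=\int_{V_{c_j}}\alpha_j^q>0 .
\end{equation}

Take $\nu\colon\hat Y\to\tX|_U$ as in Lemma~\ref{lem:general}(ii), and a
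continuous family $\omega$ of K\"ahler classes on the fibers of $\hat Y$. The
classes $\nu^*\alpha_j$ are semipositive. Every irreducible
$\hat V\subset\hat Y_c$ of dimension $q$ deforms to the nearby fibers, so in the
limit
\[
\int_{\hat V}(\nu^*\alpha+t\omega)^q\ge t^q\int_{\hat V}\omega^q>0
\qquad(t>0).
\]
By the numerical criterion \cite[Theorem 4.2]{DP04},
$\nu^*\alpha+\varepsilon\omega$ is K\"ahler for every $\varepsilon>0$. So
$\nu^*\alpha$ is nef. It has positive volume by \eqref{eq:positive}, hence is
big \cite[Theorem 0.5]{DP04}. Bigness descends under modifications, and so does
nefness \cite{Paun98}. Thus $\alpha$ is nef and big.

By Collins--Tosatti \cite[Theorem 1.1]{CT15}, the non-K\"ahler locus of a nef
and big class on a compact complex manifold is the union of the positive
dimensional subvarieties on which its top power vanishes. By
\eqref{eq:positive} this locus is empty, so $\alpha$ is K\"ahler. It follows
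that $\alpha(c,g)$ is K\"ahler throughout $M'$.

\emph{Step 3: boundedness.} Since $O$ is closed, the set
$O'=O\cap\{W_s:s\in K\}$ is compact. Let $G'$ be given by
Lemma~\ref{lem:orbit}(ii). For $c\in\sigma^{-1}(K)\setminus N$, choose
$(c,g)\in M$ and write $g=g'l$ with $g'\in G'$ and $l\in L^0$. As $L^0$ is
connected, $(c,g')\in M$. So we may take $H_K=G'x_0$. Finally, if every $W_c$
annihilates $x_0$, then $G$ fixes $x_0$.
\end{proof}

\section{Compactness of multiplier ideals}\label{sec:compact}

This section makes no assumption on the fibers. Its purpose is the following
result.

\begin{theorem}\label{thm:compact}
Let $\pi\colon X\to S$ be a family, $K\subset S$ a compact set and $m>0$. The
ideals $\cJ(T)$, where $T$ is a closed positive $(1,1)$-current of mass at most
$m$ on a fiber over $K$, form a relatively compact subset of $\cD(X/S)$.
\end{theorem}

We fix a sequence of such currents $T_j$ on $X_{s_j}$, with $s_j\to s_0$, and
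put $Z=X_{s_0}$. Let $\fb_j\subset\cO_X$ be the ideal of the subspace of
$X_{s_j}$ defined by $\cJ(T_j)$. We also fix a free ultrafilter on the set of
indices. Assertions about sequences are required to hold for all $j$ in some set
of the ultrafilter, and limits are taken along it. It suffices to show that the
subspaces defined by $\fb_j$ have a limit in $\cD(X)$.

\subsection{Bounded sequences and approximate resolutions}

For a Banach space $E$, let $\Ob(E)$ be the following sheaf on $X$. A germ at
$x$ is represented by a sequence $u=(u_j)$ of holomorphic maps to $E$, defined
and uniformly bounded on a neighborhood of $x$ independent of $j$. Put
$\Ob=\Ob(\C)$. By Montel's theorem a section $u$ of $\Ob$ has a holomorphic
limit $u_\infty$. We regard holomorphic functions as constant sequences.

A \emph{scale} is a bounded sequence $\rho=(\rho_j)$ of nonnegative numbers. It
is \emph{infinitesimal} if its limit is zero. We write $u=O(\rho)$ when
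$u\in\rho\,\Ob(E)$. In particular $O(0)=0$.

A \emph{box} is a product of compact intervals, possibly reduced to points, in
the real and imaginary parts of local coordinates. We use three classical facts.

\begin{enumerate}[label=\textup{(\alph*)},leftmargin=*]
\item For a box $\Pi$ and $q>0$ one has $H^q(\Pi,\Ob)=0$. Indeed, the
$\dbar$-equation can be solved near $\Pi$ with bounds, and sequences of forms
with uniformly bounded derivatives give a fine resolution. Since $\rho\,\Ob$ is
either zero or isomorphic to $\Ob$, the sheaf $\Ob/\rho\,\Ob$ is acyclic on
$\Pi$ too, and its sections lift to $\Ob$.

\item Let a box be cut into two boxes $\Pi',\Pi''$ with a common face. A square
matrix $g$ over $\Ob$ near that face, with $g_\infty=1$, factors as
$g'(g'')^{-1}$, where $g',g''$ are defined near $\Pi',\Pi''$ and have limit $1$.
This is Cartan's lemma with bounds \cite[Chapter III]{GR79}.

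\item Let $(L_\bullet,d)$ be a finite free resolution of a quotient of
$L_0=\cO_X$ near $x$. For a closed polydisc $Q$, let $A(Q)$ be the Banach
algebra of continuous functions on $Q$ which are holomorphic inside. Then $x$
has arbitrarily small \emph{privileged} polydisc neighborhoods $Q$
\cite[\S7]{Douady66}. This means that the complex $L_\bullet\otimes A(Q)$ is
exact in positive degrees and that all its images are closed and complemented.
\end{enumerate}

The norm of an $\ell^2$-valued function $F$ on $Q$ equals the norm of the
operator $v\mapsto v\cdot F$ from $\ell^2$ to $A(Q)$. Hence bounded operators on
$A(Q)$ act componentwise on $\ell^2$-valued functions, with the same bounds.

A \emph{lift modulo $\rho$} of $d$ is a collection of matrices $\hd_i$ over
$\Ob$ with limits $d_i$ and with $\hd_i\hd_{i+1}=O(\rho)$.

\begin{lemma}\label{lem:stalk}
Let $i\ge1$, and let $\hd_i,\hd_{i+1}$ be matrices over $\Ob_x$ with limits
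$d_i,d_{i+1}$ and product $O(\rho)$. Let $E$ be $\C$ or $\ell^2$. If
$u\in L_i\otimes\Ob(E)_x$ and $\hd_iu=O(\rho)$, then $u=\hd_{i+1}y+O(\rho)$ for
some $y\in L_{i+1}\otimes\Ob(E)_x$. If $E=\C$ and $u_\infty=0$, one can take
$y_\infty=0$.
\end{lemma}

\begin{proof}
Work with the norms on a small privileged polydisc. Because the limit complex
splits, every $u$ admits $y$ with $\|y\|\le C\|u\|$ and
$\|u-d_{i+1}y\|\le C\|d_iu\|$. Let $a$ and $b$ be the $j$-th terms of
$\hd_{i+1}$ and $\hd_i$. They converge in norm, so
\[
\|u-ay\|\le C\|bu\|+\tfrac14\|u\|,\qquad
\|b(u-ay)\|\le\|bu\|+C'\rho_j\|u\|.
\]
Replace $u$ by $u-ay$, and repeat as long as $\|u\|>4C\|bu\|$. The norm is at
least halved at each step. Whether or not the process stops, the sum $y$ of the
corrections satisfies, for the original $u$,
\[
\|y\|\le2C\|u\|,\qquad \|u-ay\|\le4C\bigl(\|bu\|+2C'\rho_j\|u\|\bigr).\qedhere
\]
\end{proof}

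\begin{lemma}\label{lem:box}
Let $\hd$ be a lift modulo $\rho$ of the whole resolution near a box $\Pi$.
\begin{enumerate}[label=\textup{(\roman*)}]
\item If $i\ge1$ and $u\in L_i\otimes\Ob(\Pi)$ satisfies $\hd_iu=O(\rho)$, then
$u=\hd_{i+1}y+O(\rho)$ near $\Pi$. If $\rho$ is infinitesimal and $u_\infty=0$,
one can take $y_\infty=0$.
\item If $u\in\Ob(\Pi)$ has the form $\hd_1y+O(\rho)$ near each point of $\Pi$,
then it has this form near $\Pi$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:stalk}, the complex $L_\bullet\otimes\Ob/\rho\,\Ob$ is a finite
resolution of its cokernel. Its terms are acyclic on $\Pi$, so it remains exact
on taking sections. This proves everything except the last assertion of (i).
For that, write $u=\varepsilon u'$ with $u'$ bounded and with an infinitesimal
scale $\varepsilon\ge\rho$, $\varepsilon_j>0$. Then apply the first assertion to
$u'$ and the scale $\rho/\varepsilon$.
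\end{proof}

\subsection{Uniform generation}

\begin{definition}
An \emph{atlas} consists of an open cover $(U_\alpha)$ of $X$ and sections
$F^\alpha$ of $\Ob(\ell^2)$ over $U_\alpha$ such that:
\begin{enumerate}[label=\textup{(\roman*)}]
\item near each point of $U_\alpha$, the components of $F_j^\alpha$ generate
$\fb_j$;
\item near each point of $U_\alpha\cap U_\beta$ one has $F^\alpha=\Gamma F^\beta$,
with $\Gamma$ a section of $\Ob(\mathcal L(\ell^2))$;
\item the sheaf $\cM\subset\Ob$ of all products $g\cdot F^\alpha$,
$g\in\Ob(\ell^2)$, equals $\Ob$ outside $Z$.
\end{enumerate}
Its \emph{limit ideal} $\fl\subset\cO_X$ is the sheaf of limits of sections of
$\cM$.
\end{definition}

The sheaf $\cM$ is well defined by (ii). Expand $g$ in a Taylor series and use
that ideals are closed under locally uniform limits. This shows that $\fl$ is
generated on $U_\alpha$ by the limits of $v\cdot F^\alpha$, where $v$ runs over
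the bounded sequences in $\ell^2$. Hence $\fl$ is coherent, and it is the unit
ideal outside $Z$.

The next lemma is a local form of Siu's uniform global generation \cite{Siu98}.
We prove it by extension from the diagonal, as in \cite{DEL00}.

\begin{lemma}\label{lem:atlas}
An atlas exists.
\end{lemma}

\begin{proof}
Cover $Z$ by finitely many charts $\Omega_\alpha\times V$ with coordinates
$(z,s)$, where $\Omega_\alpha$ is a ball and $\pi(z,s)=s$. After shrinking the
balls, the mass bound gives potentials $\varphi_j^\alpha$ of $T_j$ on
$\Omega_\alpha\times\{s_j\}$ which are bounded in $L^1$. They are uniformly
bounded above on compact sets. Their differences are pluriharmonic, hence
locally uniformly bounded on overlaps.

Let $e_j^\alpha$ be an orthonormal basis of the space of holomorphic functions on
$\Omega_\alpha$ which are square integrable for the weight
$e^{-\varphi_j^\alpha}$. We view it as a map to $\ell^2$. By the mean value
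inequality these maps are locally uniformly bounded.

Let $\Omega'\subset\Omega_\alpha$ be a ball, and let $u$ be holomorphic on
$\Omega'$ with $\int_{\Omega'}|u|^2e^{-\varphi_j^\alpha}\le1$. Regard $u$ as a
function on the diagonal $\{z=w\}$ of $\Omega_\alpha\times\Omega'$. The
Ohsawa--Takegoshi theorem \cite{OT87} extends it to a function $\tilde u(z,w)$
whose norm for the weight $e^{-\varphi_j^\alpha(z)}$ is bounded independently of
$j$. The extension of least norm is linear in $u$. Expanding
$\tilde u(z,w)=g(w)\cdot e_j^\alpha(z)$, we obtain
\[
u=g\cdot e_j^\alpha\quad\text{on }\Omega',\qquad
\int_{\Omega'}|g|_{\ell^2}^2\le C .
\]
In particular the components of $e_j^\alpha$ generate $\cJ(T_j)$. Applied to
$u=v\cdot e_j^\beta$, $v\in\ell^2$, the construction gives uniformly bounded
transition operators on the fibers $X_{s_j}$.

Put $F_j^\alpha(z,s)=(e_j^\alpha(z),\,s-s_j)$. The transition relations extend
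off the fiber, with an error which is a bounded combination of the components
of $s-s_j$. On $X\setminus Z$ take the generator $1$. It is compatible with the
others, since there some component of $s-s_j$ is locally a unit of $\Ob$.
\end{proof}

\subsection{Flatness modulo a scale}

\begin{definition}\label{def:flat}
Let $\tau$ be an infinitesimal scale. An atlas is \emph{flat modulo $\tau$} if
for every $x\in X$ there is a finite row $f$ of elements of $\cM_x$, whose
limits generate $\fl_x$, with the following property.
\begin{itemize}
\item[$(*)$] If $u\in\cM_x$ and $u_\infty=f_\infty q_0$ for a holomorphic column
$q_0$, then $u=fq+O(\tau)$ for a column $q$ over $\Ob_x$ with $q_\infty=q_0$.
\end{itemize}
\end{definition}

Property $(*)$ does not depend on $f$. Let $f'$ be another row in $\cM_x$ whose
limits generate $\fl_x$, and write $f_\infty=f'_\infty B$. By $(*)$,
$f'B=fC+O(\tau)$ with $C_\infty=1$, so that $f=f'BC^{-1}+O(\tau)$. If
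$u_\infty=f'_\infty q_0$, then $(*)$ gives $u-f'q_0=fq+O(\tau)$ with
$q_\infty=0$. Hence $u=f'(q_0+BC^{-1}q)+O(\tau)$, which is $(*)$ for $f'$.

The following lemma turns this local condition into one on a box of fixed size.
Its proof follows Cartan's method of attaching syzygies.

\begin{lemma}\label{lem:lift}
Suppose that the atlas is flat modulo $\tau$. Let $(L_\bullet,d)$ be a finite
free resolution of $\cO_X/\fl$ near a box $\Pi$. Let $f$ be a row of sections of
$\cM$ near $\Pi$ with $f_\infty=d_1$. Then $d$ has a lift modulo $\tau$ near
$\Pi$ with $\hd_1=f$. Moreover, every section of $\cM$ near $\Pi$ has the form
$fq+O(\tau)$.
\end{lemma}

\begin{proof}
The second assertion follows from the first, from $(*)$ and from
Lemma~\ref{lem:box}(ii). We prove the first by induction on the real dimension
of $\Pi$.

Let $\Pi$ be a point. Property $(*)$ with $u=0$ gives $\hd_2$. Suppose that
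$\hd_i$ has been constructed, with $i\ge2$. The columns of $\hd_id_{i+1}$ have
limit zero and are annihilated by $\hd_{i-1}$ modulo $\tau$. By
Lemma~\ref{lem:stalk}, $\hd_id_{i+1}=\hd_iy+O(\tau)$ with $y_\infty=0$. Put
$\hd_{i+1}=d_{i+1}-y$.

In general, write $\Pi$ as the product of a box and an interval. By induction
there is a lift near every slice. After subdividing the interval, it suffices to
glue lifts $\hd'$ and $\hd''$ given near two boxes with a common face. Near this
face we construct matrices $g_i$ with limit $1$ such that $g_0=1$, $g_1=1$ and
\[
\hd'_ig_i=g_{i-1}\hd''_i+O(\tau).
\]
Given $g_{i-1}$ with $i\ge2$, the matrix $g_{i-1}\hd''_i-\hd'_i$ has limit zero
and is annihilated by $\hd'_{i-1}$ modulo $\tau$. By Lemma~\ref{lem:box}(i) it
equals $\hd'_iy+O(\tau)$ with $y_\infty=0$. Take $g_i=1+y$.

Factor $g_i=g_i'(g_i'')^{-1}$ by (b), trivially for $i\le1$. The lifts
$(g'_{i-1})^{-1}\hd'_ig'_i$ and $(g''_{i-1})^{-1}\hd''_ig''_i$ agree modulo
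$\tau$ near the face. By (a), their difference splits into two terms which are
$O(\tau)$ near the two boxes. After subtracting these terms the lifts glue. The
first differential has not been changed.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:compact}}

\begin{proof}[Proof of Theorem~\ref{thm:compact}]
Increasing sequences of coherent ideals which are trivial outside the compact
set $Z$ are stationary. We may therefore choose an atlas whose limit ideal $\fl$
is maximal among the limit ideals of all atlases.

\emph{Step 1: the scale of the remainders.} Near each point of $Z$ choose the
following data:
\begin{itemize}
\item a box $\Pi$ in a chart of the atlas, with generators $F$;
\item a row $f$ of sections $v\cdot F$ whose limits generate $\fl$ near $\Pi$;
\item a resolution $(L_\bullet,d)$ near $\Pi$ with $d_1=f_\infty$;
\item a privileged polydisc $Q\subset\Pi$ around the point.
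\end{itemize}
We keep finitely many such data, for which the interiors of the polydiscs cover
$Z$.

Let $V_0$, $V_1$ and $V_2$ be closed complements of $\im d_1$, $\ker d_1$ and
$\ker d_2$ in the complex $L_\bullet\otimes A(Q)$. The maps
\[
V_1\oplus V_0\longrightarrow A(Q),\qquad(q,r)\longmapsto f_jq+r,
\]
converge in norm to an isomorphism. Hence they have uniformly bounded inverses.
Let $\rem_j\colon A(Q)\to V_0$ be the second component of the inverse. We divide
$F$ and $fd_2$ in this way. Inside $Q$ we obtain
\begin{equation}\label{eq:division}
F=fq+r,\qquad f\hd_2=r',
\end{equation}
where $r=\rem F$ is $\ell^2$-valued, $r'=\rem(fd_2)$, and $\hd_2$ has limit
$d_2$.

Let $\rho_j$ be the largest of the norms of $r_j$ and $r'_j$ on the finitely many
polydiscs $Q$. The scale $\rho$ is infinitesimal. Indeed, choose unit vectors
$v_j$ which nearly realize the norms of the $r_j$. The limit of $v\cdot F$ is a
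section of $\fl$ near $Q$, so it lies in $\im d_1$ by Theorem B. Its remainder
is therefore zero. The same holds for $fd_2$, whose limit vanishes.

The columns of $d_2$ generate the relations of $f_\infty$ at every point. Hence
\eqref{eq:division} shows that the atlas is flat modulo $\rho$. Outside $Z$ there
is nothing to check.

\emph{Step 2: the scale $\rho$ is minimal.} Suppose that the atlas is flat modulo
$\tau$. We claim that $\rho_j\le C\tau_j$.

Let $\hd^{\,\tau}$ be the lift near $\Pi$ given by Lemma~\ref{lem:lift}. The maps
\[
V_1\oplus V_2\longrightarrow L_1\otimes A(Q),\qquad
(e,e')\longmapsto e+\hd^{\,\tau}_2e',
\]
converge to an isomorphism. So for every bounded sequence $y$ of columns we have
$fy=fe+O(\tau)$ on $Q$, with $e\in V_1$. Since $\rem(fe)=0$, it follows that
$\|\rem(fy)\|\le C\tau$. This applies to the columns of $d_2$. By
Lemma~\ref{lem:lift}, we also have $v\cdot F=fy+O(\tau)$ near $\Pi$ for the
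vectors $v_j$ of Step 1. The claim follows.

\emph{Step 3: rescaling the remainders.} Suppose that $\rho_j>0$. On the
interior of each $Q$ put
\[
F'=(F,\ r/\rho,\ r'/\rho),
\]
and on $X\setminus Z$ take $1$. These sections are bounded, and their components
generate $\fb_j$. We show that they form an atlas.

Fix a point interior to one of the polydiscs, and use the notation of that
polydisc. Near this point, the remainders coming from any other polydisc have the
form $u=\Gamma F$, with $\Gamma$ bounded, and they satisfy $u=O(\rho)$. By
\eqref{eq:division},
\[
u=f(\Gamma q)+\Gamma r,\qquad\text{hence}\qquad f(\Gamma q)=O(\rho).
\]
Lemma~\ref{lem:stalk} gives $\Gamma q=\hd_2y+\rho y'$ with $y$ and $y'$ bounded.
Therefore
\[
u/\rho=(r'/\rho)\,y+fy'+\Gamma(r/\rho),
\]
which is the required transition relation.

The limit ideal of $F'$ contains $\fl$, so it equals $\fl$ by maximality. Cover
$Z$ by the interiors of finitely many smaller privileged polydiscs, each lying in
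the interior of some $Q$. On these, divide $r/\rho$ and $r'/\rho$ by $f$ as in
Step 1. All the limits concerned are sections of $\fl$, so the new remainders are
$O(\varepsilon)$ for a single infinitesimal scale $\varepsilon$. Substitution in
\eqref{eq:division} gives
\[
F=f(q+\rho q')+O(\varepsilon\rho),\qquad
f(\hd_2-\rho q'')=O(\varepsilon\rho),
\]
with $q'$ and $q''$ bounded. Thus the original atlas is flat modulo
$\varepsilon\rho$. This contradicts Step 2. We conclude that $\rho=0$.

\emph{Step 4: convergence.} Now $f_j$ generates $\fb_j$ inside each $Q$, and the
rows belonging to different polydiscs are locally related by bounded matrices. By
Lemma~\ref{lem:lift} with $\tau=0$, each $f_j$ is the first differential of an
actual complex, and these complexes converge to the resolution of $\cO_X/\fl$.

Shrink the cover, and record the differentials together with finitely many
transition matrices. We obtain a convergent sequence in a Banach space of
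holomorphic matrices. It lies in the Banach analytic subspace $\Theta$ defined by
the equations $d^2=0$ and the transition relations. At the limit point the
complexes are resolutions. So near this point their cokernels glue to an anaflat
quotient of the structure sheaf \cite[\S8]{Douady66}, whose support near $Z$ is
proper over $\Theta$. The universal property of the Douady space, which holds for
Banach analytic parameter spaces \cite[\S9]{Douady66}, gives a morphism from a
neighborhood of the limit point to $\cD(X)$. By continuity, the subspaces defined
by $\fb_j$ converge to the subspace defined by $\fl$.
\end{proof}

\section{Proof of the main theorem}\label{sec:main}

Let $B$ be an irreducible component of $\cB_p(X/S)$. We may assume that $p<n$
and that its cycles $Z_b$ are nonzero. Write $X_b$ for the fiber containing
$Z_b$. Let $\cI$ be the ideal of the support of the universal cycle in
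$X\times_SB$. Its image $\cI_b\subset\cO_{X_b}$ has zero set $|Z_b|$.

The universal cycle has finitely many components, and their general fibers are
reduced and have no components in common. Hence the multiplicities of $Z_b$ are
bounded by a constant for $b$ outside a negligible subset of the smooth locus of
$B$.

\subsection{Adapted ideals}

\begin{definition}\label{def:adapted}
A pair $(b,\fa)\in B\times_S\cD$ is \emph{adapted} if the blow-up
$\mu\colon\tX_b\to X_b$ of $\fa$ has the following properties. Here
$\fa\,\cO_{\tX_b}=\cO(-A)$.
\begin{enumerate}[label=\textup{(\roman*)}]
\item The space $\tX_b$ is smooth, $\fa=\mu_*\cO(-A)$, and
$\cI_b\,\cO_{\tX_b}=\cO(-E)$ for a divisor $E$.
\item For some $x\in H^2(X_b,\R)$, both $\mu^*x-[A+R]$ and $\mu^*x-[A+E+R]$ are
K\"ahler, where $R$ is the Jacobian divisor.
\end{enumerate}
\end{definition}

\begin{lemma}\label{lem:adapted}
If $X_b$ is in class $\cC$, there is an adapted pair $(b,\fa)$. If $X_b$ has a
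K\"ahler class $a$, one can take $x$ to be a positive multiple of $a$.
\end{lemma}

\begin{proof}
By Hironaka's theorems there is a sequence $\mu\colon\tX_b\to X_b$ of blow-ups
with smooth centers such that $\tX_b$ is K\"ahler and $\cI_b$ becomes invertible.
The space $H^{1,1}(\tX_b,\R)$ is spanned by pull-backs and exceptional divisors.
Since the K\"ahler cone is open, it contains a class $\mu^*x_1-[A_1]$ with $A_1$
an integral exceptional divisor. If $a$ is K\"ahler, we can take for $-A_1$ any
$\mu$-ample exceptional divisor and for $x_1$ a large multiple of $a$.

In either case $-A_1$ is $\mu$-ample. For large $k$, put $A=kA_1$ and
$\fa=\mu_*\cO(-A)$. This is an ideal, because $A$ is exceptional. It generates
$\cO(-A)$, and its blow-up is $\tX_b$. Condition (ii) holds with $x=kx_1$ once
$k$ is large enough.
\end{proof}

\subsection{Properness}

\begin{proposition}\label{prop:proper}
Let $\pi$ be a family of $\pdbar$-manifolds for which $R^2\pi_*\R$ is constant.
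Suppose that $X_b$ is in class $\cC$ for all $b$ in a Zariski open subset of $B$.
Then $B$ is proper over $S$.
\end{proposition}

\begin{proof}
\emph{Step 1: a family of K\"ahler models.} Consider the smallest closed analytic
subset of $B\times_S\cD$ containing all adapted pairs. It has countably many
irreducible components, and adapted pairs are Zariski dense in each of them. By
Lemma~\ref{lem:adapted}, the images of these components in $B$ cannot all be
negligible. So one component $P$ is generically submersive over $B$. Write
$c=(b,\fa_c)$ for its points.

Let $\mu\colon\tX\to X\times_SP$ be the blow-up of the universal ideal. By generic
flatness and generic base change for proper maps, the fibers of $\tX$ over a
Zariski open subset of $P$ are the blow-ups of the ideals $\fa_c$. For the same
reason, each of the three conditions in Definition~\ref{def:adapted}(i) either
holds on a Zariski open subset of $P$ or fails on one. Since adapted pairs are
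Zariski dense, all three hold.

We thus find a smooth connected Zariski open set $P^\circ\subset P$ over which
$\tX$ is a family and $A$, $E$, $R$ are divisors on $\tX$, restricting to the
corresponding divisors on each fiber. We may assume that $P^\circ$ is submersive
over the smooth locus of $B$, and that all $X_b$ occurring over $P^\circ$ are in
class $\cC$. The set $P^\circ$ contains an adapted pair $c_0$.

\emph{Step 2: two multiplier ideals.} For $c\in P^\circ$ put
\[
\fa'_c=\mu_*\cO(-A_c-E_c)\subset\fa_c=\mu_*\cO(-A_c).
\]
The two ideals agree outside $|Z_b|$. They generate $\cO(-A_c-E_c)$ and
$\cO(-A_c)$ respectively, because $\fa_c\cI_b\subset\fa'_c$. Hence they differ at
every point of $\mu(E_c)=|Z_b|$, and
\begin{equation}\label{eq:supp}
\supp(\fa_c/\fa'_c)=|Z_b| .
\end{equation}

Fix a compact set $K\subset S$. Apply Proposition~\ref{prop:transport} at $c_0$,
once with $D=A+R$ and once with $D=A+E+R$. By Lemma~\ref{lem:current}, for every
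$c\in P^\circ$ over $K$ and outside a negligible set, the ideals $\fa_c$ and
$\fa'_c$ are multiplier ideals of closed positive currents whose classes lie in a
bounded set. By Lemma~\ref{lem:mass} these currents have bounded mass.

\emph{Step 3: compactness.} By Theorem~\ref{thm:compact}, the pairs
$(\fa_c,\fa'_c)$ just considered lie in a compact subset of $\cD\times_S\cD$.
Lemma~\ref{lem:support} and \eqref{eq:supp} bound the volumes of $|Z_b|$. After
enlarging the negligible set, the multiplicities of $Z_b$ are bounded too. So the
points $c=(b,\fa_c)$ lie in a compact subset of $B\times_S\cD$.

These points are dense in the part of $P$ over the interior of $K$, and $P$ is
closed. Since $K$ is arbitrary, $P$ is proper over $S$, and hence over $B$. By
Remmert's theorem its image in $B$ is analytic. The image has interior points and
$B$ is irreducible, so $P$ maps onto $B$. Thus $B$ is proper over $S$.
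\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $S'\to S$ be a finite \'etale cover on which $R^2\pi_*\R$ becomes constant.
An irreducible component of $B\times_SS'$ is an irreducible component of the
relative Barlet space over $S'$, and it maps onto $B$. It is proper over $S'$ by
Proposition~\ref{prop:proper}. Hence $B$ is proper over $S$.
\end{proof}

Corollary~\ref{cor:conj} follows at once.

\begin{proof}[Proof of Theorem~\ref{thm:disc}]
Case (i) is a special case of Proposition~\ref{prop:proper}.

Assume (ii). The image of $a$ in the holomorphic bundle $H^2/F^1$ over
$\Delta\setminus\{0\}$ vanishes on an open set. Hence $a$ has type $(1,1)$ on
every $X_t$ with $t\ne0$. By Proposition~\ref{prop:transport} with $\tX=X$ and
$D=0$, it is K\"ahler for all but countably many $t$.

We now use Li's mass estimate \cite[Proposition 3.3]{Li26}. For a family over the
disc with K\"ahler fibers over $t\ne0$, it states the following. If a smoothly
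varying real class has type $(1,1)$ for $t\neq0$ and is pseudoeffective on a
dense set of fibers, then the masses of the closed positive currents in this
class are bounded as $t\to0$. Together with Lemma~\ref{lem:mass}, it bounds the
masses of the positive currents in $a$ on $X_t$, $t\neq0$, over every compact
subset of $\Delta$.

If $B$ lies over a single point $t\ne0$, it is compact because $X_t$ is K\"ahler.
Otherwise we repeat the proof of Proposition~\ref{prop:proper}, using only
adapted pairs for which $x$ is a positive multiple of $a$. By
Lemma~\ref{lem:adapted} such pairs exist over all points of $B$ outside a
negligible set. We take $P^\circ$ over $\Delta\setminus\{0\}$. By the last
assertion of Proposition~\ref{prop:transport}, the currents of Step 2 then lie in
one fixed multiple of $a$. So their masses are bounded over compact subsets of
$\Delta$. Step 3 is unchanged, since Theorem~\ref{thm:compact} needs no
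hypothesis on $X_0$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:uniruled}]
We follow Fujiki \cite{Fujiki81}. It suffices to treat the case where $S$ is a
ball. Suppose that $X_{s_0}$ is covered by rational curves. By countability and
Sard's theorem there is a nonconstant map $f\colon\PP^1\to X_{s_0}$ with
$f^*T_{X_{s_0}}$ globally generated. Then $f^*T_X$ is globally generated too.
Hence the deformations of $f$ in $X$ are unobstructed and sweep out an open
subset of $X$. They lie in fibers of $\pi$.

Let $B'\subset\cB_1(X/S)$ be the smallest closed analytic set containing their
image cycles. It is irreducible, hence proper over $S$ by
Theorem~\ref{thm:main}. Geometric genera are constant on a Zariski open subset of
$B'$, so the general cycle of $B'$ has only rational components. The same holds
for all its cycles, because rational curves specialize to unions of rational
curves. The union of these cycles is a closed analytic subset of $X$ with
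interior points, so it is all of $X$. Thus every fiber is covered by rational
curves.
\end{proof}

\end{document}
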